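\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bn}{\mathbf n}
\newcommand{\bm}{\mathbf m}
\newcommand{\bj}{\mathbf j}
\newcommand{\be}{\mathbf e}
\newcommand{\bze}{\mathbf 0}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dio}{\mathrm{dio}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

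\begin{document}

\title[Localization at all couplings]{Localization at all couplings for Maryland-type quasiperiodic operators on $\Z^d$ with flat pieces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove uniform Anderson localization for quasiperiodic operators with smooth Maryland-type sampling functions and Diophantine frequencies, in every dimension, at every coupling, and for every phase. The sampling function may have finitely many flat pieces of arbitrary lengths and positions, including those which produce infinite lattice clusters of constant potential. As an application, we obtain localization at large disorder for monotone functions without any smoothness, provided that the clusters are well separated.
\end{abstract}
\maketitle

\section{Introduction}
Our starting point is the work \cite{KKPS} of Kachkovskiy, Krymski, Parnovski, and Shterenberg on the operators
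\begin{equation}
\label{eq_h}
(H(x)\psi)(\bn)=\ep(\Delta\psi)(\bn)+f(x+\omega\cdot\bn)\psi(\bn),\qquad (\Delta\psi)(\bn)=\sum_{|\bm-\bn|=1}\psi(\bm),
\end{equation}
acting on $\ell^2(\Z^d)$. Here $\omega\in\R^d$ is Diophantine, and $f$ is of {\it Maryland type}: it is $1$-periodic and runs from $-\infty$ to $+\infty$ on $(-1/2,1/2)$ without decreasing. The main theorem of \cite{KKPS} allows $f$ to have flat pieces, and gives localization under three kinds of restrictions. The hopping $\ep$ has to be small. The sites that sample the flat pieces have to form bounded clusters, far from each other. Finally, the eigenvalues on each cluster have to be separated. The authors of \cite{KKPS} suggest that localization may fail once the clusters become infinite.

Let us recall what else is known. The Maryland model $f(x)=\tan\pi x$ is exactly solvable and is localized for all $\ep$ and $d$, see \cite{GFP,FP,Simon}. For $d=1$, non-perturbative results for general monotone $f$ with $f'\ge c>0$ were obtained in \cite{JK1,K,JK2}, and for long range hopping in \cite{Cao}. Jitomirskaya, Levi, and Stoiber \cite{JLS} have recently treated, also for $d=1$, all non-constant bounded monotone $C^1$ functions, with arbitrary flat pieces. For $d\ge2$, all results known to us beyond the solvable model require small $\ep$, see \cite{BLS,KPS1,CSZ,KPS2}. The most general of them, by Cao, Shi, and Zhang \cite{CSZ} and by Kachkovskiy, Parnovski, and Shterenberg \cite{KPS2}, need no smoothness, but exclude flat pieces.

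Our main result is Theorem \ref{th_main}. Suppose that $f$ is smooth, has a simple pole at $1/2$, and has finitely many critical values. The theorem states that {\it for every $d$, every Diophantine $\omega$, every $\ep>0$, and every $x$, the operator $H(x)$ has an orthonormal basis of uniformly exponentially localized eigenvectors}. For such $f$, therefore, all three restrictions of \cite{KKPS} can be dropped, and infinite clusters do not destroy localization. For instance, $f$ may vanish on $99\%$ of the period. When $d\ge2$, the absence of a smallness condition on $\ep$ appears to be new even for strictly increasing real analytic $f$.

The functions in \cite{KKPS} need not be smooth. In Theorem \ref{th_rough}, we approximate a general monotone function by smooth ones and obtain localization for small $\ep$, under an explicit separation condition on the clusters. This result contains the localization statement of the main theorem of \cite{KKPS}. It needs no assumptions on the cluster eigenvalues, and $f$ may be discontinuous or bounded. Non-smooth functions with infinite clusters, or with large $\ep$, remain outside the scope of both theorems.

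The proof of Theorem \ref{th_main} does not use perturbation theory. At a fixed energy, the Cayley transform and Aubry duality turn the eigenvalue equation into an equation $Wu=u$, where $W$ is a unitary operator on the {\it one-dimensional} lattice. For the Maryland model, $W$ is a weighted shift, which is the reason for its solvability. In general $W$ has infinite range. However, monotonicity of $f$ gives it a non-negative commutator with the position operator, and a unique continuation argument shows that flat pieces do not spoil the strict positivity that we need. We deduce that $Wu=u$ has exactly one tempered solution up to a factor, just as for a shift. A scalar cohomological equation then produces a rapidly decaying eigenvector of $H(x)$. Exponential decay is recovered afterwards from the separation of eigenvalues.

\section{Preliminaries: assumptions on $f$, Cayley transform, and duality}
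We write $\T=\R/\Z$ and $\|t\|=\dist(t,\Z)$. The symbol $|\bn|$ denotes the $\ell^1$ norm, and $\la\bn\ra=\max\{1,|\bn|\}$. The standard bases of $\ell^2(\Z^d)$ and $\Z^d$ are $\{e_\bn\}$ and $\{\be_j\}$. Throughout the paper,
\begin{equation}
\label{eq_dio}
\|\omega\cdot\bn\|\ge C_{\dio}|\bn|^{-\tau},\qquad \bn\in\Z^d\setminus\{\bze\},
\end{equation}
for some $C_{\dio},\tau>0$. We call $x+\omega\cdot\bn\in\T$ the {\it phase} of the site $\bn$. At most one site has phase $1/2$; it will be called the {\it pole site}. As in \cite{KKPS}, we impose the Dirichlet condition at the pole site $\bn$, and count $e_\bn$ as an eigenvector with eigenvalue $\infty$.

\begin{defn}
The family $H(x)$ is {\it uniformly localized} if there are $C,\gamma>0$ such that, for every $x\in\R$, the operator $H(x)$ has an orthonormal basis of eigenvectors $\{\psi_\bm\}_{\bm\in\Z^d}$ with distinct eigenvalues and
$$
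|\psi_\bm(\bn)|\le Ce^{-\gamma|\bn-\bm|},\qquad \bm,\bn\in\Z^d.
$$
\end{defn}
This property includes Anderson localization. By expansion in the eigenbasis, it also gives $\sup_t|\la e^{itH(x)}e_\bm,e_\bn\ra|\le C'e^{-\gamma|\bn-\bm|/2}$ away from the pole site.

\subsection{The sampling function} In Theorem \ref{th_main} we assume the following.
\begin{itemize}
\item[(f1)] $f$ is $1$-periodic, non-decreasing and $C^\infty$ on $(-1/2,1/2)$, and $f(x)\to\pm\infty$ as $x$ tends to $\pm1/2$ within that interval.
\item[(f2)] $1/f$ extends to a $C^\infty$ function near $1/2$, with non-zero derivative at $1/2$.
\item[(f3)] $f$ takes finitely many values on the set $\{f'=0\}$.
\end{itemize}
Condition (f3) means that $\{f'=0\}$ consists of finitely many intervals and points. Put $\phi=\pi^{-1}\arctan f$ on $(-1/2,1/2)$, and extend it by $\phi(1/2)=1/2$ and $\phi(x+1)=\phi(x)+1$. Then
$$
\phi\in C^\infty(\R),\qquad \phi'\ge0,\qquad \phi'(1/2)>0.
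$$
We denote the Fourier coefficients of the smooth periodic function $b=e^{2\pi i\phi}$ by $b_k$.

\subsection{The Cayley transform} This transformation is the one used for the Maryland model in \cite{GFP,FP,Simon}. We parametrize the energy as $E=\tan\pi y$, so that $y=1/2$ corresponds to $E=\infty$. With $\phi_\bn=\phi(x+\omega\cdot\bn)$, the equation $H(x)\psi=E\psi$ becomes
\begin{equation}
\label{eq_eigen}
\ep\cos(\pi y)\cos(\pi\phi_\bn)(\Delta\psi)(\bn)+\sin(\pi(\phi_\bn-y))\psi(\bn)=0,\qquad\bn\in\Z^d.
\end{equation}
This form incorporates our conventions on the pole site. For $\theta\in\T^d$, let
$$
h(\theta)=2\ep\sum_{j=1}^d\cos2\pi\theta_j,\qquad p=e^{i\pi y}\bigl(\cos\pi y+i(h\cos\pi y-\sin\pi y)\bigr),\qquad a=e^{-2\pi iy}\,p/\overline p.
$$
The function $p=1+\frac i2(1+e^{2\pi iy})h$ is smooth, $1$-periodic in $y$, and never vanishes. Differentiating its argument, we find
\begin{equation}
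\label{eq_a_derivative}
a^{-1}\partial_ya=-2\pi i\,|p|^{-2}.
\end{equation}
We use the Fourier transform $\widehat\xi(\theta)=\sum_\bn\xi(\bn)e^{-2\pi i\bn\cdot\theta}$, and denote a Fourier multiplier by the same letter as its symbol. The multipliers $a$, $p^{\pm1}$, $\overline p^{\,\pm1}$ have rapidly decaying kernels, and therefore act on polynomially bounded sequences. For a periodic function $g$, let $g_x$ be the operator of multiplication by $g(x+\omega\cdot\bn)$. Define the unitary operator
$$
U(x,y)=a\,b_x.
$$

\begin{lem}
\label{lem_cayley}
Let $\psi$ be polynomially bounded and $\xi=p\psi$. Then $U(x,y)\xi=\xi$ is equivalent to \eqref{eq_eigen}. Suppose that these equations hold and $\cos\pi y\ne0$. Then $\xi(\bn)=0$ implies $\psi(\bn)=\ep(\Delta\psi)(\bn)=0$, and away from the pole site
\begin{equation}
\label{eq_xi_psi}
|\xi(\bn)|^2=\cos^2(\pi y)\bigl(1+f(x+\omega\cdot\bn)^2\bigr)|\psi(\bn)|^2.
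\end{equation}
\end{lem}
\begin{proof}
Put $c=\cos\pi y$ and $Q=c\ep\Delta-\sin\pi y$, so that $\xi=e^{i\pi y}(c+iQ)\psi$. The equation $U\xi=\xi$ is equivalent to
$$
b_x(c+iQ)\psi=(c-iQ)\psi.
$$
Moving all terms to the left and dividing by $2ie^{i\pi\phi_\bn}$, we get \eqref{eq_eigen}. If $\xi(\bn)=0$, then both sides of the last display vanish at $\bn$, and hence so do $c\psi$ and $Q\psi$. Finally, $Q\psi=-cf_x\psi$ away from the pole site, which gives \eqref{eq_xi_psi}.
\end{proof}

\subsection{The dual family} On $\ell^2(\Z)$, consider the unitary operators $W=W_\theta$ with matrix elements
$$
W_\theta(k,l)=a(\theta+k\omega)\,b_{k-l}.
$$
Let $(Ku)_k=ku_k$, and let $\Phi\ge0$ be the convolution with the Fourier coefficients of $\phi'$. Since $b'=2\pi i\,b\phi'$, we have
\begin{equation}
\label{eq_commutator}
[K,W]=W\Phi.
\end{equation}
Expansion of $b$ in a Fourier series shows that, for rapidly decaying $\xi$,
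\begin{equation}
\label{eq_bloch}
u_k=e^{-2\pi ikx}\,\widehat\xi(\theta+k\omega)\quad\text{implies}\quad (W_\theta u)_k=e^{-2\pi ikx}\,\widehat{U(x,y)\xi}(\theta+k\omega).
\end{equation}
Letting $\xi$ depend on $x$ and integrating the formula for $u_k$ over $x\in\T$, one obtains a unitary map from $L^2(\T;\ell^2(\Z^d))$ onto $L^2(\T^d;\ell^2(\Z))$. This is Aubry duality, in the form used in \cite{GJLS}. It takes the direct integrals of $U(x,y)$ and $\phi'_x$ to those of $W_\theta$ and $\Phi$.

We will also need a homotopy to the Maryland model. From now on, $W$ and $\Phi$ are constructed from the function
$$
\phi^s(x)=(1-s)\phi(x)+sx,\qquad s\in[0,1],
$$
so that $s=0$ is the original problem. Fix a compact interval $\cI\subset(0,\infty)$. If $\phi'>0$ everywhere, we also allow $\cI\subset[0,\infty)$. The parameters range over the compact connected set
$$
\cM=\{(\theta,y,\ep,s)\}=\T^d\times\T\times\cI\times[0,1].
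$$
For any derivative $\partial^\alpha$ in these parameters and any $N$,
\begin{equation}
\label{eq_w_decay}
|\partial^\alpha W(k,l)|\le C_{\alpha,N}\la k-l\ra^{-N}\quad\text{on }\cM.
\end{equation}

\section{Two properties of Schr\"odinger eigenvectors}
\subsection{Unique continuation into the flat pieces}
In \cite{KKPS}, unique continuation is used to transfer monotonicity into a bounded cluster. We need a version in which the geometry of the clusters plays no role. It combines the dimension count of Delyon and Souillard \cite{DS} with an elementary analogue of the uniqueness theorem of Matei and Meyer \cite{MM} for simple quasicrystals. A one-dimensional statement of this kind is proved in \cite{JLS} by means of return words; that proof also modifies $f$ where the solution vanishes.

\begin{lem}
\label{lem_unique}
Assume {\rm(f1)--(f3)}, and let $\ep>0$, $E\in\R$, $F=\{\phi'=0\}\subset\T$. Suppose that $\psi\colon\Z^d\to\C$ satisfies $\ep\Delta\psi+f_x\psi=E\psi$ at the sites with phases in $F$, and $\psi=\Delta\psi=0$ at all other sites. Then $\psi\equiv0$.
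\end{lem}
\begin{proof}
The set $F$ is a finite disjoint union of compact sets $F_i$, on which $f$ takes constant values $E_i$. Choose an integer $q$ so large that the closed $1/q$-neighborhoods of the $F_i$ are disjoint, and $\T\setminus F$ contains a closed arc of length $1/q$. Let $\widetilde f$ be equal to $E_i$ on the neighborhood of $F_i$, and to zero elsewhere. Then
$$
\ep\Delta\psi+\widetilde f_{x'}\psi=E\psi\quad\text{on }\Z^d,\quad\text{whenever }\|x'-x\|\le1/q.
$$
Hence each translate $\psi(\cdot+\bm)$ solves one of the $q$ equations with $x'\in\{0,1/q,\ldots,(q-1)/q\}$.

Let $\Lambda=\{1,\ldots,L\}^d$. A solution of any one of these equations is determined on $\Lambda$ by its values at the sites of $\Lambda$ with $n_1\le2$ or with $n_i\in\{1,L\}$ for some $i\ge2$. Indeed, the value at any other $\bn\in\Lambda$ is found from the equation at $\bn-\be_1$, by induction in $n_1$. Thus, the restrictions to $\Lambda$ of all translates of $\psi$ span a space of dimension at most $2dqL^{d-1}$.

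On the other hand, there is a set $\Lambda'\subset\Lambda$ with at least $L^d/q$ elements such that $\omega\cdot\Lambda'$ lies in a single arc of length $1/q$. Taking $L>2dq^2$, we find numbers $c_\bn$, not all zero, with
$$
\sum_{\bn\in\Lambda'}c_\bn\psi(\bn+\bm)=0\quad\text{for all }\bm\in\Z^d.
$$
The points $\omega\cdot\bn$ are distinct. Solve this relation for the term with $c_\bn\ne0$ whose point is the rightmost in the arc. We obtain $\delta>0$ with the following property: the value of $\psi$ at a site with phase $t$ is a linear combination, possibly empty, of its values at sites with phases in $[t-1/q,t-\delta]$.

Consequently, if $\psi$ vanishes at all sites with phases in $[t_1,t_2]$, where $t_2-t_1\ge1/q$, then the same is true for $[t_1,t_2+\delta]$. Starting from an arc in $\T\setminus F$, we cover $\T$ in finitely many steps.
\end{proof}

\subsection{From polynomial to exponential decay}
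Let $H=\ep\Delta+V$, where $V$ is real and may be infinite at one site. Suppose that $H$ has an orthonormal basis of eigenvectors $\{\psi_\bm\}_{\bm\in\Z^d}$ with eigenvalues $E_\bm$. If $\chi$ is the indicator of a finite set, then
\begin{equation}
\label{eq_cutoff}
(E_\bm-E_{\bm'})\la\chi\psi_{\bm'},\psi_\bm\ra=\ep\la[\Delta,\chi]\psi_{\bm'},\psi_\bm\ra
\end{equation}
for finite $E_\bm,E_{\bm'}$. If exactly one of them is infinite, then $\la\chi\psi_{\bm'},\psi_\bm\ra=0$. Put
$$
T(0)=1,\qquad T(L)=\sup_{|\bn-\bm|\ge L}|\psi_\bm(\bn)|,\quad L=1,2,\ldots.
$$
The next lemma is a doubling argument in the spirit of multi-scale analysis \cite{FS}, in a situation where there are no resonances to consider.

\begin{lem}
\label{lem_bootstrap}
Let $\sigma=2\tau+4d$. Suppose that, for some $M\ge1$ and $\varkappa>0$,
\begin{equation}
\label{eq_boot_1}
|\psi_\bm(\bn)|\le M\la\bn-\bm\ra^{-\sigma},\qquad |E_\bm-E_{\bm'}|\ge\varkappa|\bm-\bm'|^{-\tau}\quad(\bm\ne\bm').
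\end{equation}
There is $c_*=c_*(d,\tau)>0$ such that, if
\begin{equation}
\label{eq_boot_2}
\ell^\sigma T(\ell)\le c_*M^{-3}(1+\ep/\varkappa)^{-2}
\end{equation}
for some integer $\ell\ge1$, then $T(L)\le L^{-\sigma}e^{-L/\ell}$ for all $L\ge\ell$.
\end{lem}
\begin{proof}
The constants $C$ below depend only on $d$ and $\tau$. Let $T_2(R)=\max_{0\le i\le R}T(i)T(R-i)$. Fix $\psi=\psi_{\bm'}$, an integer $R\ge1$, and a site $\bn$ with $t=|\bn-\bm'|>R$. Let $\chi$ be the indicator of the ball $B=\{\bj\colon|\bj-\bn|\le R\}$. Then
$$
\psi(\bn)=\sum_\bm\la\chi\psi,\psi_\bm\ra\psi_\bm(\bn).
$$
For $\bm\in B$, we have $0<|\bm-\bm'|\le2t$, and we use \eqref{eq_cutoff}. The vector $[\Delta,\chi]\psi$ is supported on the sites $\bj$ with $|\bj-\bn|\in\{R,R+1\}$, and for them $|\psi_\bm(\bn)\psi_\bm(\bj)|\le T_2(R)$. For $\bm\notin B$, we use $|\psi_\bm(\bn)|\le T(R)\le T_2(R)$ and $\sum_\bm|\psi_\bm(\bj)|\le CM$. Together, these estimates give
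$$
|\psi(\bn)|\le CM(1+\ep/\varkappa)\,t^{\sigma/2}\,T_2(R)\max_{|\bj-\bn|\le R+1}|\psi(\bj)|.
$$

Now let $t\ge L\ge4$ and $R=\lfloor L/2\rfloor-1$. Since $2(R+1)\le L$, we can apply this inequality twice. We arrive at sites at distance at least $t-L$ from $\bm'$, where $|\psi|\le M\la t-L\ra^{-\sigma}$. As $t\le(L+1)\la t-L\ra$, we obtain
\begin{equation}
\label{eq_doubling}
T(L)\le\Gamma L^\sigma T_2(R)^2,\qquad\Gamma=CM^3(1+\ep/\varkappa)^2\ge1.
\end{equation}

Put $\delta=e^{-5}6^{-2\sigma}\Gamma^{-1}$, and choose $c_*$ so that the right hand side of \eqref{eq_boot_2} equals $8^{-\sigma}e^{-8}\delta$. We prove by induction that $T(L)\le\delta L^{-\sigma}e^{-L/\ell}$ for $L\ge\ell$. For $L\le8\ell$, this follows from $T(L)\le T(\ell)$. Let $L>8\ell$. Then $R\ge(L-3)/2\ge L/3$. For $0\le i\le R/2$, we have $R-i\ge L/6>\ell$. The inductive assumption and the bound $T\le1$ give
$$
T(i)\le e^{1-i/\ell},\qquad T(R-i)\le\delta(L/6)^{-\sigma}e^{-(R-i)/\ell}.
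$$
Hence $T_2(R)\le e\delta(L/6)^{-\sigma}e^{-R/\ell}$, and \eqref{eq_doubling} yields
$$
T(L)\le\Gamma e^56^{2\sigma}\delta^2L^{-\sigma}e^{-L/\ell}=\delta L^{-\sigma}e^{-L/\ell},
$$
which completes the induction.
\end{proof}

\section{Tempered solutions of the dual equation}
In this section and the next one, we assume (f1)--(f3). All constants are uniform on $\cM$. We begin with an estimate of Mourre type for $W$ at the spectral point $1$.

\begin{prop}
\label{prop_mourre}
There is $c_0>0$ such that $\Phi+(W-1)^*(W-1)\ge c_0$ on $\cM$.
\end{prop}
\begin{proof}
The left hand side is norm continuous on the compact set $\cM$. It therefore suffices to fix $(y,\ep,s)$ and find a positive lower bound valid for almost every $\theta$. If $(\phi^s)'>0$ everywhere, then $\Phi$ itself has such a bound. We may thus assume $s=0$ and $\ep>0$. By duality, we need to bound $\phi'_x+(U-1)^*(U-1)$ from below, uniformly in $x$.

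If there is no such bound, then there are phases $x_j$ and unit vectors $\xi_j$ such that the numbers
$$
r_j(\bn)=\phi'(x_j+\omega\cdot\bn)|\xi_j(\bn)|^2+|(U(x_j,y)\xi_j-\xi_j)(\bn)|^2
$$
satisfy $\sum_\bn r_j(\bn)\le1/j$. Let $Z=\sum_\bn\la\bn\ra^{-d-1}$. Summation over $\bm$ shows that, for at least one $\bm$,
$$
0<\sum_\bn\la\bn-\bm\ra^{-d-1}\bigl(|\xi_j(\bn)|^2+jr_j(\bn)\bigr)\le2Z|\xi_j(\bm)|^2.
$$
Translate this site to the origin, changing $x_j$ accordingly, and rescale $\xi_j$. We then have $\xi_j(\bze)=1$, $|\xi_j(\bn)|^2\le2Z\la\bn\ra^{d+1}$, and $r_j(\bn)\to0$ for each $\bn$. Along a subsequence, $x_j\to x$ in $\T$ and $\xi_j\to\xi$ pointwise. The limit is polynomially bounded and, by dominated convergence,
$$
\xi(\bze)=1,\qquad U(x,y)\xi=\xi,\qquad\phi'_x\xi=0.
$$
If $y=1/2$, then $p=1$, and \eqref{eq_eigen} shows that $\xi$ is supported on the pole site. This is impossible, since $\phi'(1/2)>0$. If $y\ne1/2$, then Lemma \ref{lem_cayley} shows that $\psi=p^{-1}\xi$ satisfies the assumptions of Lemma \ref{lem_unique}. Hence $\xi=0$, again a contradiction.
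\end{proof}

Next, we construct two inverses of $1-W$, each of which decays on one side of the diagonal. The proof is a version of the method of Mourre \cite{Mourre} and Jensen--Mourre--Perry \cite{JMP}; see \cite{FRT} for unitary operators, and \cite{AK} for a related use of monotonicity. We give the details, since we need smoothness in the parameters.

\begin{prop}
\label{prop_green}
There are matrices $G^\pm(k,l)$, $k,l\in\Z$, with entries in $C^\infty(\cM)$, such that:
\begin{enumerate}
\item $|G^\pm(k,l)|\le C\la k-l\ra$.
\item $|G^\pm(k,l)|\le C_N\la k-l\ra^{-N}$ for every $N$, if $\pm(l-k)\ge0$.
\item $(1-W)G^\pm=G^\pm(1-W)=1$ as matrix products.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $w\in C_0^\infty(\R)$ with $w(t)=e^{-t}$ on $[-1,1]$. For small real $\eta\ne0$, let
$$
W^\eta(k,l)=w(\eta(k-l))\,W(k,l).
$$
Since $|w(t)-1+t|\le Ct^2$ on $\R$, relations \eqref{eq_commutator} and \eqref{eq_w_decay} give, in the operator norm,
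\begin{equation}
\label{eq_first_order}
1-W^\eta=W(W^*-1+\eta\Phi)+O(\eta^2).
\end{equation}
Let $V$ be either $W$ or $W^*$. Suppose that $\|u\|=1$ and that $v=(V-1+\eta\Phi)u$ satisfies $\|v\|\le c_0|\eta|/2$. Then $\|(W-1)u\|=\|(V-1)u\|=O(\eta)$. Taking squared norms in $(1-\eta\Phi)u=Vu-v$, we also get
$$
2|\eta|\la\Phi u,u\ra\le2\|v\|+O(\eta^2),\quad\text{so that}\quad\la\Phi u,u\ra\le c_0/2+O(\eta).
$$
For small $|\eta|$, this contradicts Proposition \ref{prop_mourre}. Thus $W^*-1+\eta\Phi$ and its adjoint are both bounded below by $c_0|\eta|/2$. By \eqref{eq_first_order}, there is $\eta_0\in(0,1)$ such that $G^\eta=(1-W^\eta)^{-1}$ exists for $0<|\eta|\le\eta_0$, with norm at most $C/|\eta|$. Differentiating the inverse, we obtain
\begin{equation}
\label{eq_g_bound}
\|\partial^\alpha G^\eta\|\le C_\alpha|\eta|^{-1-|\alpha|}.
\end{equation}

The operator $R^\eta=\partial_\eta W^\eta+[K,W^\eta]$ has the entries
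$$
R^\eta(k,l)=(k-l)\,(w'+w)(\eta(k-l))\,W(k,l),
$$
which vanish for $|k-l|\le1/|\eta|$. Hence $\|\partial^\alpha R^\eta\|\le C_{\alpha,N}|\eta|^N$ for all $N$. Differentiating the inverse of $e^{itK}(1-W^\eta)e^{-itK}$ in $\eta$ and in $t$, at $t=0$, we find
$$
\partial_\eta G^\eta+[K,G^\eta]=G^\eta R^\eta G^\eta.
$$
In view of \eqref{eq_g_bound}, it follows that, for all $\alpha$ and $N$,
\begin{equation}
\label{eq_ode}
\left|\partial_\eta\left(e^{\eta(k-l)}\partial^\alpha G^\eta(k,l)\right)\right|\le C_{\alpha,N}|\eta|^Ne^{\eta(k-l)}.
\end{equation}
Therefore the limits $G^\pm(k,l)=\lim_{\eta\to\pm0}G^\eta(k,l)$ exist in $C^\infty(\cM)$.

Put $\eta_1=\eta_0/\la k-l\ra$. For $|\eta|\ge\eta_1$, the bound $|G^\eta(k,l)|\le C\la k-l\ra$ follows from \eqref{eq_g_bound}. It extends to $0<|\eta|<\eta_1$ by integration of \eqref{eq_ode} from $\pm\eta_1$. This proves (1), and also (3) by dominated convergence. For $l\ge k$, integration of \eqref{eq_ode} over $(0,\eta_0)$ gives
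$$
|G^+(k,l)|\le Ce^{-\eta_0(l-k)}+C_N\int_0^{\eta_0}\eta^Ne^{-\eta(l-k)}\,d\eta.
$$
This is (2) for $G^+$. For $G^-$, one integrates over $(-\eta_0,0)$.
\end{proof}

Let $\cX$ be the Hilbert space of sequences with $\sum_k\la k\ra^{-4}|u_k|^2<\infty$, and let
$$
\cL=\{u\in\cX\colon Wu=u\}.
$$
We will count the solutions with the help of the flux through the origin. Compare \cite{ABJ}, where a non-zero flux index is shown to produce absolutely continuous spectrum.

\begin{thm}
\label{th_line}
The space $\cL$ is one-dimensional at every point of $\cM$. Near each point, it is spanned by a sequence whose coordinates are smooth functions of the parameters.
\end{thm}
\begin{proof}
Let $P$ be the indicator of $\{k\ge0\}$, and put
$$
J=PW-WP,\qquad\rho=G^+-G^-,\qquad\Pi=\rho J.
$$
If $J(k,l)\ne0$, then $|k-l|=|k|+|l|$. Thus $J(k,l)$ decays rapidly in both indices, and $|\Pi(k,l)|\le C_N\la k\ra\la l\ra^{-N}$. By dominated convergence, $\Pi$ is a Hilbert--Schmidt operator on $\cX$ which depends continuously on the parameters in that norm. Since $(1-W)\rho=0$, its range lies in $\cL$.

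Let $u\in\cL$. Then
$$
Ju=(1-W)Pu=-(1-W)(1-P)u.
$$
The double series for $(G^+(1-W)Pu)_k$ converges absolutely. Indeed, $G^+(k,j)$ decays rapidly as $j\to+\infty$, the sum $\sum_{l\ge0}|(1-W)(j,l)u_l|$ decays rapidly as $j\to-\infty$, and both are polynomially bounded in $j$. Hence $G^+Ju=Pu$. In the same way, $G^-Ju=-(1-P)u$. Subtracting, we get $\Pi u=u$.

Thus $\Pi$ is a norm continuous family of projections onto $\cL$. As $\cM$ is connected, $\dim\cL$ is constant. At $s=1$ we have $b(x)=e^{2\pi ix}$, and the equation $Wu=u$ reads
\begin{equation}
\label{eq_shift}
u_k=a(\theta+k\omega)u_{k-1}.
\end{equation}
Since $|a|=1$, it follows that $\dim\cL=1$. In particular, $\rho\ne0$ everywhere on $\cM$. The columns of $\rho$ belong to $\cL$ and have smooth coordinates, so a non-zero column proves the second claim.
\end{proof}

\section{Construction of the eigenvectors and the main theorem}
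Let $\mathcal S(\Z^d)$ be the space of rapidly decaying sequences, with its usual seminorms.

\begin{prop}
\label{prop_branch}
There are $Y(x)\in\R$ and $\Psi(x)=\Psi(x;\cdot)\in\mathcal S(\Z^d)$, depending smoothly on $(x,\ep)\in\R\times\cI$, with the following properties, where $\cE=\tan\pi Y$.
\begin{enumerate}
\item $Y'>0$, $Y(1/2)=1/2$, $Y(x+1)=Y(x)+1$, and $\Psi(x+1)=\Psi(x)$.
\item For every $x$, the vectors $\psi_\bm(\bn)=\Psi(x+\omega\cdot\bm;\bn-\bm)$ form an orthonormal basis of eigenvectors of $H(x)$, with eigenvalues $E_\bm=\cE(x+\omega\cdot\bm)$.
\item For $|x|<1/2$, we have $\cE'(x)\ge\sum_\bn f'(x+\omega\cdot\bn)|\Psi(x;\bn)|^2$, where the pole site is omitted from the sum.
\item If $0\in\cI$, then $|\Psi(x;\bze)|=1$ at $\ep=0$, and $|\cE(x)-f(x)|\le2d\ep$ for $|x|<1/2$.
\end{enumerate}
\end{prop}
\begin{proof}
{\it Step 1: a scalar cocycle.} By Theorem \ref{th_line}, the spaces $\cL$ form a smooth complex line bundle over $\cM$; its transition functions are ratios of non-vanishing smooth coordinates. Over $\{s=1\}$, it has a non-vanishing section, namely the solution of \eqref{eq_shift} with $u_0=1$. Parallel transport in $s$, with respect to any smooth connection, extends it to a smooth non-vanishing section $u$ over $\cM$. We will display only its dependence on $\theta$.

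Since $W_{\theta+\omega}(k,l)=W_\theta(k+1,l+1)$ and $\dim\cL=1$, there is a smooth function $\mu\colon\cM\to\C\setminus\{0\}$ such that
$$
u_{k+1}(\theta)=\mu(\theta)u_k(\theta+\omega),\qquad k\in\Z.
$$
At $s=1$, we have $e^{2\pi iy}\mu(\theta)=(p/\overline p)(\theta+\omega)$. Replacing $h$ by $th$, $t\in[0,1]$, deforms this function to $1$ within $\C\setminus\{0\}$. Since $\{s=1\}$ is a deformation retract of $\cM$, it follows that $\mu=e^{-2\pi iy}e^{g}$ for some $g\in C^\infty(\cM;\C)$. From now on, $s=0$.

\smallskip
{\it Step 2: the cohomological equation.} Let $g_0=\int_{\T^d}g\,d\theta$. By \eqref{eq_dio}, the Fourier series solution of
$$
v(\theta+\omega)-v(\theta)=g(\theta)-g_0
$$
is smooth in $(\theta,y,\ep)$. Replacing $u$ by $e^vu$, we turn $\mu$ into the number $\nu=e^{-2\pi iy+g_0}$, which does not depend on $\theta$. Thus
$$
u_k(\theta)=\nu^ku_0(\theta+k\omega).
$$
In particular, for each $(y,\ep)$ the function $u_0$ is not identically zero. Both half-orbits of $\theta$ are dense in $\T^d$ and $u\in\cX$, so that $|\nu|=1$. Therefore $\nu=e^{-2\pi iX(y)}$, where $X(y)=y-g_0/(2\pi i)$ is real, smooth in $(y,\ep)$, and satisfies $X(y+1)=X(y)+1$.

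Define $\xi^y$ by $\widehat{\xi^y}=u_0$, put $\psi^y=p^{-1}\xi^y$, and divide both by $\|\psi^y\|$. These are smooth $\mathcal S(\Z^d)$-valued functions of $(y,\ep)\in\T\times\cI$. By \eqref{eq_bloch},
\begin{equation}
\label{eq_fixed}
U(X(y),y)\xi^y=\xi^y,
\end{equation}
and hence $\psi^y$ is a normalized solution of \eqref{eq_eigen} with $x=X(y)$. At $y=1/2$, it is supported on a single site, which is the pole site. By continuity, that site does not depend on $\ep$. We translate it to the origin, which changes $X$ by a constant. After adding an integer to $X$, we have $X(1/2)=1/2$.

\smallskip
{\it Step 3: monotonicity.} Differentiate \eqref{eq_fixed} in $y$ and take the inner product with $\xi^y$. The terms with $\partial_y\xi^y$ cancel, since $U^*\xi^y=\xi^y$. Using \eqref{eq_a_derivative}, we obtain
\begin{equation}
\label{eq_hf}
X'(y)\sum_\bn\phi'(X(y)+\omega\cdot\bn)|\xi^y(\bn)|^2=\la|p|^{-2}\xi^y,\xi^y\ra=1.
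\end{equation}
Thus $X'>0$. The functions $Y=X^{-1}$ and $\Psi(x)=\psi^{Y(x)}$ satisfy (1). Claim (3) follows from \eqref{eq_hf}, \eqref{eq_xi_psi}, and $\pi\phi'=f'/(1+f^2)$.

\smallskip
{\it Step 4: completeness.} We use averaging over the phase, as in \cite{JK0}. By translation, $\psi_\bm$ is an eigenvector of $H(x)$ with eigenvalue $E_\bm$. These eigenvalues are distinct by (1), so that the vectors are orthonormal. The function
$$
\beta(x)=\sum_\bm|\psi_\bm(\bze)|^2=\sum_\bm|\Psi(x+\omega\cdot\bm;-\bm)|^2
$$
is continuous, because the series converges uniformly. It is at most $1$ by Bessel's inequality, and its integral over $\T$ equals $\int_\T\|\Psi(x)\|^2dx=1$. Hence $\beta\equiv1$. Since $\sum_\bm|\psi_\bm(\bn)|^2=\beta(x+\omega\cdot\bn)$, every $e_\bn$ belongs to the closed span of the $\psi_\bm$. This proves (2).

\smallskip
{\it Step 5: the case $0\in\cI$.} Here $\phi'>0$ everywhere. At $\ep=0$, equation \eqref{eq_eigen} forces $\psi^y$ to be supported on one site. By continuity in $y$, this site is the origin, and so $\cE=f$. For fixed $|x|<1/2$, the eigenvalue equations at $\ep$ and $\ep'$ give
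$$
(\cE_\ep-\cE_{\ep'})\la\Psi_\ep,\Psi_{\ep'}\ra=(\ep-\ep')\la\Delta\Psi_\ep,\Psi_{\ep'}\ra.
$$
Thus $|\partial_\ep\cE|\le\|\Delta\|=2d$, which proves (4).
\end{proof}

We can now state the main result.

\begin{thm}
\label{th_main}
Let $d\ge1$, let $\omega$ satisfy \eqref{eq_dio}, and let $f$ satisfy {\rm(f1)--(f3)}. Then, for every $\ep>0$, the family \eqref{eq_h} is uniformly localized. In particular, $H(x)$ satisfies Anderson localization for all $x\in\R$.

The eigenvalues of $H(x)$ are $\cE(x+\omega\cdot\bm)$, $\bm\in\Z^d$, where $\cE$ is $1$-periodic and is an increasing $C^\infty$ diffeomorphism of $(-1/2,1/2)$ onto $\R$. The integrated density of states equals $\cE^{-1}(E)+1/2$, and is therefore $C^\infty$ with positive derivative.
\end{thm}
\begin{proof}
Apply Proposition \ref{prop_branch} with any $\cI\ni\ep$. Since $\cE'\ge\pi\min Y'>0$, the second inequality in \eqref{eq_boot_1} holds with $\varkappa=\pi C_{\dio}\min Y'$. Since $\Psi(x)$ decays rapidly, uniformly in $x$, the first one holds with some $M$, and \eqref{eq_boot_2} holds for some large $\ell$. These constants do not depend on $x$. Lemma \ref{lem_bootstrap} gives
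$$
|\psi_\bm(\bn)|\le e^{1-|\bn-\bm|/\ell}.
$$
Finally, the integrated density of states at $E$ is
$$
\int_\T\sum_{\bm\colon E_\bm\le E}|\psi_\bm(\bze)|^2\,dx=\int_{\{\cE\le E\}}\|\Psi(x)\|^2\,dx=\cE^{-1}(E)+1/2,
$$
where we shifted the variable $x$ by $\omega\cdot\bm$ in each term.
\end{proof}

\section{Particular cases and non-smooth sampling functions}
\subsection{Examples} The following operators are covered by Theorem \ref{th_main} for all $\ep>0$.

\smallskip
{\noindent\bf Example 1: infinite clusters.} Let $d\ge2$, $\omega_1,\omega_2>0$, and $\omega_1+\omega_2\le L<1$. Take a smooth even periodic function $\phi'\ge0$ with mean $1$, whose zero set in $\T$ is $[-L/2,L/2]$. Let $\phi(0)=0$ and $f=\tan\pi\phi$. If the phase of $\bn$ lies in the flat piece, then so does the phase of $\bn+\be_1$ or of $\bn-\be_2$. Hence every connected component of the zero set of the potential is infinite. Nevertheless, localization holds at all energies. For this class of functions, this settles the question raised in the introduction of \cite{KKPS}.

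\smallskip
{\noindent\bf Example 2: no flat pieces.} One can take $f(x)=\tan\pi x+g(x)$ in any dimension, where $g$ is any smooth $1$-periodic function with $g'>-\pi$.

\subsection{Monotone functions without regularity}
At large disorder and for separated clusters, the estimates of Theorem \ref{th_main} can be made independent of the smoothness of $f$. This leads to the following result, in which (f1)--(f3) are not assumed.

\begin{thm}
\label{th_rough}
Let $\omega$ satisfy \eqref{eq_dio}, and let $f\colon(-1/2,1/2)\to\R$ be non-decreasing and extended periodically. Suppose that there are a compact set $F\subset(-1/2,1/2)$ and an integer $D\ge0$ such that:
\begin{itemize}
\item[(r1)] $f(z')-f(z)\ge z'-z$ whenever $[z,z']\subset(-1/2,1/2)\setminus F$.
\item[(r2)] $F\cap(F+\omega\cdot\bn)=\varnothing$ in $\T$ whenever $D<|\bn|\le30(D+1)$.
\end{itemize}
Then there is $\ep_0>0$ such that the family \eqref{eq_h} is uniformly localized for $0<\ep<\ep_0$.
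\end{thm}
\begin{proof}
Put $r=30(D+1)$ and $\ell=15(D+1)$. Let $F_\delta$ denote the closed $\delta$-neighborhood of $F$. Fix $\delta\in(0,1/4)$ so small that $F_{3\delta}$ lies in $[-1/2+\delta,1/2-\delta]$ and satisfies (r2), and that $\|\omega\cdot\bn\|>2\delta$ for $0<|\bn|\le r$.

In Steps 1--3, we consider in place of $f$ an arbitrary function satisfying (f1), (f2), and
\begin{equation}
\label{eq_class}
f'>0,\qquad f'\ge1\text{ outside }F_\delta,\qquad|f|\le A\text{ on }[-1/2+\delta,1/2-\delta].
\end{equation}
We apply Proposition \ref{prop_branch} with $\cI=[0,1]$. The constants $c,C$ and the required smallness of $\ep$ will depend only on $d,C_{\dio},\tau,D,\delta,A$. Fix $|x|<1/2$, and let $\psi=\psi_\bze=\Psi(x)$ and $E=\cE(x)$.

\smallskip
{\it Step 1: separation of eigenvalues.} We follow the idea of \cite{KKPS} of combining unique continuation with the Hellmann--Feynman formula. Let $S$ be the set of sites with phases in $F_\delta$. We claim that
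\begin{equation}
\label{eq_mass}
\|\psi\|_{\ell^2(\Z^d\setminus S)}\ge c\,\ep^{D+1}.
\end{equation}
If $|E|\ge A+1$, the eigenvalue equation gives $\|\psi\|_{\ell^2(S)}\le2d\ep$, which is enough. Let $|E|<A+1$. By (r2), the set $S$ splits into clusters of diameter at most $D$, at mutual distances greater than $r$. Fix a cluster $S'$. By the choice of $\delta$, at most one site $\bn^*$ within distance $1$ of $S'$ has its phase within $\delta$ of $1/2$. If $\bn\in S'$, and either $n_1\le n_1^*$ or there is no such site, then the equation at $\bn-\be_1$ gives
$$
|\psi(\bn)|\le C\ep^{-1}\max\{|\psi(\bj)|\colon|\bj-\bn|\le2,\ j_1<n_1\}.
$$
After at most $D+1$ iterations, we reach sites outside $S$ within distance $2$ of $S'$. For $n_1>n_1^*$, we argue symmetrically, using the equation at $\bn+\be_1$. Summing the squares over all clusters, we get $\|\psi\|_{\ell^2(S)}\le C\ep^{-D-1}\|\psi\|_{\ell^2(\Z^d\setminus S)}$, and \eqref{eq_mass} follows.

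By Proposition \ref{prop_branch}(3), we have $\cE'\ge c\,\ep^{2(D+1)}$. Thus the second inequality in \eqref{eq_boot_1} holds for all phases, with $\varkappa=c\,\ep^{2(D+1)}$.

\smallskip
{\it Step 2: a barrier around the origin.} Consider the interval $I=\{z\in(-1/2,1/2)\colon|f(z)-f(x)|\le\delta\}$, and let $\mathcal R\ni\bze$ be the set of sites with phases in $I$. By \eqref{eq_class}, $|I\setminus F_\delta|\le2\delta$. Hence either $|I|\le2\delta$ or $I\subset F_{3\delta}$. In both cases, $\mathcal R$ contains no sites with $D<|\bn|\le r$.

By Proposition \ref{prop_branch}(4), the potential differs from $E$ by at least $\delta/2$ outside $\mathcal R$. Iterating the eigenvalue equation, we get $|\psi(\bn)|\le(4d\ep/\delta)^{\dist(\bn,\mathcal R)}$. The sites with $|\bn|\in\{\ell-1,\ell\}$ are at distance at least $14(D+1)$ from $\mathcal R$. Thus, for the indicator $\chi$ of $\{|\bn|<\ell\}$,
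\begin{equation}
\label{eq_barrier}
\|[\Delta,\chi]\psi\|\le C\ep^{14(D+1)}.
\end{equation}

\smallskip
{\it Step 3: continuity in $\ep$.} The function
$$
\mathfrak m(\ep)=\sup_{x,\bn}\la\bn\ra^\sigma|\Psi(x;\bn)|
$$
is continuous, and $\mathfrak m(0)=1$. Put $M=2\ell^\sigma$, and suppose that $\mathfrak m\le M$ on $[0,\ep_1]$, where $\ep_1$ is small. For $0<\ep\le\ep_1$, let $t_\bm=\la\chi\psi,\psi_\bm\ra$. For $\bm\ne\bze$, we have two estimates:
$$
|t_\bm|\le C\ep^{12(D+1)}|\bm|^\tau,\qquad|t_\bm|\le C|\bm|^{-\sigma}.
$$
The first follows from \eqref{eq_cutoff}, \eqref{eq_barrier}, and Step 1, and the second from $\mathfrak m\le M$. Since $t_\bze=\|\chi\psi\|^2$ and $\sigma-\tau>d$, Parseval's identity gives
$$
t_\bze(1-t_\bze)=\sum_{\bm\ne\bze}|t_\bm|^2\le C\ep^{12(D+1)}<1/4.
$$
For fixed $x$, the number $t_\bze$ is continuous in $\ep$ and equals $1$ at $\ep=0$. It therefore stays above $1/2$, and
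$$
\|(1-\chi)\psi\|^2=1-t_\bze\le C\ep^{12(D+1)}.
$$
This holds for all $|x|<1/2$, and trivially for $x=1/2$. Hence $T(\ell)\le C\ep^{6(D+1)}$ for all phases. The right hand side of \eqref{eq_boot_2} is at least $c\,\ep^{4(D+1)}$. Lemma \ref{lem_bootstrap} thus applies, and yields
\begin{equation}
\label{eq_uniform}
\mathfrak m(\ep)\le\ell^\sigma=M/2,\qquad|\psi_\bm(\bn)|\le e^{1-|\bn-\bm|/\ell}.
\end{equation}
Consequently, $\mathfrak m$ cannot reach the value $M$ for small $\ep$. We conclude that \eqref{eq_uniform} holds for all $0<\ep<\ep_0(d,C_{\dio},\tau,D,\delta,A)$.

\smallskip
{\it Step 4: approximation.} We return to the function $f$ from the statement, and fix $x\in\R$. Choose a smooth function $f^0$ on $[-1/2,1/2]$ whose derivative takes values in $[0,1]$, vanishes on $F$, and equals $1$ outside $F_\delta$. By (r1), $g=f-f^0$ is non-decreasing. Enumerate the phases of all sites other than the pole site as $z_1,z_2,\ldots\in(-1/2,1/2)$. Choose smooth functions $g_j$ on $(-1/2,1/2)$ such that
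$$
g_j'>0,\qquad g_j(z_i)=g(z_i)+z_i/j\ \text{ for }i\le j,\qquad g_j(z)=\tan\pi z-f^0(z)\ \text{ near }\pm1/2.
$$
The functions $f_j=f^0+g_j$ satisfy (f1), (f2), and converge to $f$ at every $z_i$. Since the $z_i$ are dense, they also satisfy \eqref{eq_class} for large $j$, with $A=1+\sup_{|z|\le(1-\delta)/2}|f(z)|$.

Let $\psi_\bm^{(j)}$ and $E_\bm^{(j)}$ be the corresponding eigenvectors and eigenvalues at the phase $x$. Unless $\bm$ is the pole site, $E_\bm^{(j)}$ is bounded in $j$, by Proposition \ref{prop_branch}(4). By \eqref{eq_uniform} and a diagonal argument, along a subsequence all $\psi_\bm^{(j)}$ converge in $\ell^2$ and all finite $E_\bm^{(j)}$ converge. The limits are orthonormal eigenvectors of $H(x)$. They retain the decay bound in \eqref{eq_uniform} and the separation of eigenvalues from Step 1. The identity $\sum_\bm|\psi^{(j)}_\bm(\bn)|^2=1$ passes to the limit by dominated convergence, so the limiting system is complete.
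\end{proof}

\begin{rem}
Let us compare this with \cite[Theorem 5.2]{KKPS}, using the terminology of that paper. Every $C_{\mathrm{reg}}$-regular point has a neighborhood on which $f'\ge1$. Let $F$ be the complement in $(-1/2,1/2)$ of the union of these neighborhoods. It is compact by (gen0), it satisfies (r1), and all sites with phases in $F$ are singular. By assumptions (3), (4), and (gen4) of that theorem, two singular sites either lie in the same copy of the block $S\cup(S+\be_1)$, or are at distance at least $r(S)$. Thus (r2) holds with $D=\diam(S\cup(S+\be_1))$ if one takes $r(S)=30(D+1)+1$. The spectral assumptions (gen3) and (5), and the upper bounds on derivatives, are not needed for localization.
\end{rem}

\end{document}
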